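\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\epsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[The Critical Velocity of a Superfluid]{The Critical Velocity of a Superfluid Passing an Obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study steady flows of a superfluid past an obstacle $\Omega$,
\[
\ep^2\Delta u+u(1-|u|^2)=0\ \text{ in }\R^2\setminus\overline\Omega,\qquad \frac{\partial u}{\partial\nu}=0\ \text{ on }\partial\Omega,
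\]
with speed $\delta$ at infinity and small healing length $\ep$. Let $\delta_*$ be the speed at which the classical compressible flow past $\Omega$ first becomes sonic. We prove that the branch of stable flows issuing from the fluid at rest ends at the critical velocity
\[
\delta_\ep=\delta_*+K_*\sqrt\ep+o(\sqrt\ep).
\]
The constant $K_*>0$ is expressed through the first zero of the derivative of the Airy function, the curvature at the sonic points, and the classical flow. The formula holds whenever the classical flow reaches the speed of sound transversally, in particular for all obstacles symmetric about the direction of the stream. This proves the transonic criterion of Frisch, Pomeau and Rica and gives its first quantum correction.

Below the critical velocity there is exactly one stable flow without defects, and beyond $\delta_*$ it carries a supersonic region. Just above the critical velocity there is none.
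\end{abstract}

\section{Introduction}

How fast can a superfluid stream past a large obstacle and remain steady and stable? We answer this question for the Gross--Pitaevskii equation
\begin{equation}\label{gp}
\ep^2\Delta u+u(1-|u|^2)=0\ \text{ in }D=\R^2\setminus\overline\Omega,\qquad \frac{\partial u}{\partial\nu}=0\ \text{ on }\partial\Omega .
\end{equation}
Here $\Omega$ is a smooth, bounded, simply connected domain and $\ep>0$ is small. With the Madelung substitution $u=\sqrt n\,e^{i\Phi/\ep}$ the equation becomes
\begin{equation}\label{mad}
\ep^2\Delta\sqrt n=\sqrt n\,(n+|\nabla\Phi|^2-1),\qquad \dv(n\nabla\Phi)=0,
\end{equation}
with Neumann conditions on $n$ and $\Phi$. By a \emph{flow with speed} $\delta\in[0,1)$ we mean a smooth solution of \eqref{gp} which has this form outside some disc, with $\Phi$ single valued and with $n-1+\delta^2$ and $\nabla\Phi-\delta\vec e_2$ in $H^k$ for all $k$. If $u$ has no zeros, this form holds on all of $\overline D$. Flows that differ by a constant phase are identified.

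For $\ep=0$ we get $n=1-|\nabla\Phi|^2$ and the equation of compressible potential flow,
\begin{equation}\label{cl}
\dv A(\nabla\Phi)=0\ \text{ in }D,\qquad \frac{\partial\Phi}{\partial\nu}=0\ \text{ on }\partial\Omega,\qquad \nabla\Phi\to\delta\vec e_2\ \text{ as }|x|\to\infty,
\end{equation}
where $A(P)=(1-|P|^2)P$. The local Mach number is $M=\sqrt{2/n}\,|\nabla\Phi|$. The flow is subsonic where $\sigma:=1-3|\nabla\Phi|^2$ is positive. The facts we need about \eqref{cl} are collected in the next theorem, in which $d(x)=\operatorname{dist}(x,\partial\Omega)$ and $\kappa$ is the curvature of $\partial\Omega$.

\begin{theorem}\label{t0}
There is $\delta_*\in(0,1/\sqrt3)$ with the following properties.

\noindent (i) For $0\le\delta<\delta_*$ problem \eqref{cl} has a unique solution $\Phi^\delta$ with $\inf\sigma^\delta>0$ and $\nabla\Phi^\delta-\delta\vec e_2\in\bigcap_kH^k(D)$. The map $\delta\mapsto\nabla\Phi^\delta-\delta\vec e_2$ extends smoothly to $[0,\delta_*]$ with values in every $H^k(D)$.

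\noindent (ii) We have $\sigma^\delta\ge c\min(d,1)$ for $0\le\delta\le\delta_*$. The sonic set $\Sigma=\{\sigma^{\delta_*}=0\}\subset\partial\Omega$ is not empty. On $\Sigma$,
\[
\partial_\nu\sigma^{\delta_*}=2\kappa>0,\qquad \lambda:=-\partial_\delta\sigma^\delta\big|_{\delta=\delta_*}\ge0 ,
\]
where $\nu$ points into $D$.

\noindent (iii) If $\Omega$ is symmetric about the $x_2$-axis, then $\lambda>0$ on $\Sigma$.
\end{theorem}

Existence for $\delta<\delta_*$ is due to Bers \cite{B1,B2}. The location of sonic points and the comparison of symmetric flows go back to \cite{G,GS}, and the flow at $\delta=\delta_*$ was obtained as a weak solution in \cite{CDSW}. Since we need smoothness up to $\delta_*$, we prove the whole statement in Section \ref{s5}. For $\delta>\delta_*$ we let $\Phi^\delta$ denote the cubic Taylor polynomial of this family at $\delta_*$. In all cases we put $n^\delta=1-|\nabla\Phi^\delta|^2$.

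Frisch, Pomeau and Rica \cite{FPR} proposed that steady superflow breaks down, and vortex shedding begins, when the classical flow becomes sonic. A formal analysis of this transition is given in \cite{JPR}. Numerical continuation past a disc \cite{HB,PNB} shows a stable branch which ends at a speed $\delta_\ep$, and $\delta_\ep$ decreases to the classical value computed in \cite{R} as $\ep\to0$. Unstable steady wakes with vortices have recently been computed beyond the end of that branch \cite{GVC}.

The rigorous results stay away from the transition. Lin and Wei \cite{LW} construct a vortex free flow for each fixed $\delta<\delta_*$, and flows with a vortex when $\delta$ is small. They leave the near-sonic regime open. A construction of the first kind for a reduced model of superconductivity is in \cite{ABGS}. Without an obstacle, traveling waves are now known at all subsonic speeds \cite{GLQW}.

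To state our results, call a flow \emph{stable} if no excitation lowers its energy to second order:
\begin{equation}\label{stab}
\int_D\ep^2|\nabla\zeta|^2-(1-|u|^2)|\zeta|^2+2(u\cdot\zeta)^2\ge0\qquad\text{for all }\zeta\in C_c^\infty(\overline D;\mathbb C).
\end{equation}
Let $-\alpha=-1.0187\ldots$ be the first zero of $\mathrm{Ai}'$ and set
\begin{equation}\label{Kstar}
\Theta=\frac{4\sqrt2}{3}\,\alpha^{3/4}=1.912\ldots,\qquad K_*=\min_\Sigma\frac{\Theta\sqrt\kappa}{\lambda}\in(0,\infty].
\end{equation}
Our first result carries the vortex free flow across the sonic speed.

\begin{theorem}\label{t1}
Let $0\le K<K_*$ and let $\ep$ be small. For every $\delta\in[0,\delta_*+K\sqrt\ep]$ there is a stable flow $u_\ep^\delta=\sqrt n\,e^{i\Phi/\ep}$ with speed $\delta$ such that
\[
|n-n^\delta|+|\nabla\Phi-\nabla\Phi^\delta|+\ep|\nabla n|\le C\ep^{13/24}\quad\text{in }D .
\]
Moreover $u_\ep^0\equiv1$, and $n$ depends continuously on $\delta$ in $W^{1,\infty}(D)$.
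\end{theorem}

The error here is $o(\sqrt\ep)$. So if $0<K<K_*<\infty$, the flow with speed $\delta_*+K\sqrt\ep$ has a supersonic region.

The second result says that $K_*$ is sharp. It assumes no closeness to the classical flow. We call a flow \emph{$\eta$-regular} if $\ep\,|\nabla|u|^2|\le\eta$ in $D$. For small fixed $\eta$ this only excludes defects, such as vortex cores, across which the density changes by a definite amount within a healing length.

\begin{theorem}\label{t2}
There is $\eta_0>0$, depending only on $\Omega$, such that the following holds.

\noindent (i) Let $0\le K<K_*$. If $\ep$ is small and $0\le\delta\le\delta_*+K\sqrt\ep$, then $u_\ep^\delta$ is the only stable $\eta_0$-regular flow with speed $\delta$.

\noindent (ii) Let $K>K_*$. There is $\mu_0>0$ such that, if $\ep$ is small and $\delta_*+K\sqrt\ep\le\delta\le\delta_*+\mu_0$, there is no stable $\eta_0$-regular flow with speed $\delta$.
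\end{theorem}

Define the \emph{critical velocity} $\delta_\ep$ as the supremum of all $\bar\delta$ for which there is a family of stable flows $u^\delta$ with speeds $\delta\in[0,\bar\delta]$, with $u^0\equiv1$ and with $|u^\delta|^2$ continuous in $\delta$ in $W^{1,\infty}(D)$. This definition allows vortices and other defects.

\begin{corollary}\label{c1}
We have $\displaystyle\lim_{\ep\to0}\frac{\delta_\ep-\delta_*}{\sqrt\ep}=K_*$. The limit is finite unless $\lambda\equiv0$ on $\Sigma$. In particular it is finite if $\Omega$ is symmetric about the $x_2$-axis.
\end{corollary}

For a disc of radius $R$ this means that, to leading order, the stable branch ends when the largest local Mach number reaches $1+\alpha^{3/4}\sqrt{2\ep/R}$.

The constant $K_*$ arises as follows. Let $s$ be arclength and let $t$ be the distance to the obstacle. Near a sonic point the second variation reduces to
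\[
\int\frac{\ep^2}{2}\phi_{ss}^2+\frac23\phi_t^2+\big(2\kappa t-\lambda(\delta-\delta_*)\big)\phi_s^2 .
\]
This form loses positivity when $\lambda(\delta-\delta_*)=\Theta\sqrt{\kappa\ep}$. The critical mode has wavelength of order $\ep^{3/4}$ and lives in a layer of width $\ep^{1/2}$. The same scalings and the same kind of layer were found by formal asymptotics for the superheating field of a superconducting half space \cite{C,TCS}.

This linear instability does not by itself end the branch, since the flow might reorganize into a stable modulated state. The main point of the paper is to rule this out. We show that stability forces a bound on the tangential derivative of the velocity in $L^4$, uniformly in $\ep$. We then use the fact that, apart from the quantum pressure, the energy is a cubic polynomial in $(n,\nabla\Phi)$. We do not treat Dirichlet conditions, three dimensions, or the dynamics beyond $\delta_\ep$.

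Constants $c,C$, and those implicit in $\lesssim$, may depend on $\Omega$ and $K$ but not on $\ep$ or $\delta$. We write $\|\cdot\|_p$ for $L^p$ norms. In the collar $\cC=\{0<d<t_0\}$, with $t_0$ small, we use the coordinates $(s,t)$. In these coordinates the metric is $(1+\kappa t)^2ds^2+dt^2$.

\section{Proof of Theorem \ref{t1}}\label{s2}

\subsection{Hydrodynamic variables}
For a pair $v=(m,\phi)$ put $V(v)=(m,\nabla\phi,\ep\nabla m)$. For $V=(n,P,Z)$ put
\[
L(V)=\frac{|Z|^2}{8n}+\frac12n|P|^2+\frac14(1-n)^2 .
\]
Primes will denote derivatives in $V$. If $U=(n,\Phi)$, then $L(V(U))$ is the energy density of $u$. The system \eqref{mad} with its boundary conditions reads
\begin{equation}\label{weak}
\int_DL'(V(U))[V(v)]=0\qquad\text{for all }v\in C_c^\infty(\overline D)^2 .
\end{equation}
For any $U$ with $n>0$ let $Q_U[v,\tilde v]=\int_DL''(V(U))[V(v),V(\tilde v)]$ and $Q_U[v]=Q_U[v,v]$. Explicitly,
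\begin{equation}\label{Q}
Q_U[v]=\int_D\frac{\ep^2}{4n^3}|n\nabla m-m\nabla n|^2+n|\nabla\phi|^2+2m\nabla\Phi\cdot\nabla\phi+\frac12m^2 .
\end{equation}
At a flow this equals the form \eqref{stab} with $\zeta=u(\frac m{2n}+\frac i\ep\phi)$. By density we may take $v$ in $\mathcal E=H^1(D)\times\dot H^1(D)$. Here $\dot H^1$ consists of the functions with gradient in $L^2$, modulo constants.

We shall differentiate along smooth vector fields $T$ which are tangent to $\partial\Omega$ and have bounded derivatives. We fix two of them. The field $T_0$ has compact support and equals $\partial_s$ in $\cC$. The field $T_1$ equals $\partial_{x_1}$ for $d\ge t_0/2$ and vanishes for $d\le t_0/4$.

We have $V(Tv)=\cT V(v)$, where $\cT=T\cdot\nabla+\mathcal B(x)$ and the matrix $\mathcal B$ is made of first derivatives of $T$. For a smooth function $F(x,V)$ set $\dot F=\dv_x(FT)-F'[\mathcal BV]$. If $F$ and its derivatives are evaluated at a field $V(x)$, then
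\begin{equation}\label{ibp}
\int_D\dot F^{(j)}[W_1,\dots,W_j]+F^{(j+1)}[\cT V,W_1,\dots,W_j]+\sum_iF^{(j)}[W_1,\dots,\cT W_i,\dots,W_j]=0
\end{equation}
for decaying fields $W_i$. Indeed, the integrand is $\dv(F^{(j)}[W_1,\dots,W_j]\,T)$.

The degeneracy at sonic points is measured by $\|f\|_\cH^2=\int_\cC(tf_s^2+f_t^2)\,ds\,dt$.

\begin{lemma}\label{sub}
We have $\inf_{c\in\R}\|f-c\|_{L^2(\cC)}\lesssim\|f\|_\cH$. If $f$ has zero mean in $s$ for each $t$, then in $\cC$
\[
\||D_s|^{2/3}f\|_2+\|f\|_6\lesssim\|f\|_\cH,\qquad \|f_s\|_3\lesssim\|f\|_\cH^{7/18}\|f_s\|_\cH^{11/18}.
\]
\end{lemma}

\begin{proof}
Let $\hat f(\xi,t)$ be the Fourier coefficients in $s$, and let $E(\xi)=\int_0^{t_0}t\xi^2|\hat f|^2+|\hat f_t|^2$. On any interval $(0,l)$ with $l\ge c$, the integral $\int\tau|g|^2+|g'|^2$ controls $\|g\|_{H^1}^2$. The substitution $\tau=|\xi|^{2/3}t$ therefore gives, for $\xi\ne0$,
\[
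|\xi|^{4/3}\|\hat f\|_{L^2_t}^2+|\xi|^{10/9}\|\hat f\|_{L^3_t}^2+|\xi|^{2/3}\|\hat f\|_{L^\infty_t}^2\lesssim E(\xi).
\]
This gives the bound on $|D_s|^{2/3}f$. It gives the $L^6$ bound because $H^{1/3}\subset L^6$ on the circle. From $H^{1/6}\subset L^3$ and Minkowski's inequality we get $\|f_s\|_3^2\lesssim\sum|\xi|^{11/9}E(\xi)$, and we conclude by H\"older's inequality. For the first assertion, apply the Poincar\'e inequality in $t$ to the zero mode.
\end{proof}

\subsection{Approximate solution, norms and errors}
Fix $K\ge0$. Let $\omega$ be a small number with
\begin{equation}\label{range}
\omega\ge\sqrt\ep,\qquad 0\le\delta\le\delta_*+K\omega .
\end{equation}
In this section only $\omega=\sqrt\ep$ is needed. Larger values are used in Section \ref{s4}.

The approximate solution is $U_a=(n_a,\Phi_a)=(n^\delta,\Phi^\delta)$. We write $\sigma_a=1-3|\nabla\Phi_a|^2$, $V_a=V(U_a)$ and $Q_a=Q_{U_a}$. Let $\cR[v]$ be the left side of \eqref{weak} at $U_a$. With $r=m+2\nabla\Phi_a\cdot\nabla\phi$, completing the square in \eqref{Q} gives
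\begin{equation}\label{Qa}
Q_a[v]=\int_D\frac{\ep^2n_a}{4}\Big|\nabla\frac m{n_a}\Big|^2+\frac12r^2+2(\nabla^\perp\Phi_a\cdot\nabla\phi)^2+\sigma_a|\nabla\phi|^2 .
\end{equation}
This suggests the norm
\[
\|v\|_*^2=\int_D\ep^2|\nabla m|^2+r^2+(\nabla^\perp\Phi_a\cdot\nabla\phi)^2+(\sigma_a^++\omega)|\nabla\phi|^2 .
\]

\begin{lemma}\label{norms}
Assume \eqref{range}. Then $\sigma_a\ge c\min(d,1)-C\omega$. For $v\in\mathcal E$ and $T\in\{T_0,T_1\}$,
\begin{gather}
\omega^{1/2}\|V(v)\|_2+\|V(v)\|_{L^2(d>t_0/4)}+\|\phi\|_\cH\lesssim\|v\|_*,\label{n1}\\
c\|v\|_*^2\le Q_a[v]+C\omega\|\nabla\phi\|_2^2,\label{n2}\\
|\cR[v]|+|\cR[Tv]|\lesssim\omega^{11/4}\|v\|_* .\label{n3}
\end{gather}
Inequality \eqref{n2} remains true if the first term in \eqref{Qa} is multiplied by a fixed positive constant.
\end{lemma}

\begin{proof}
The bound on $\sigma_a$ follows from Theorem \ref{t0}. It gives $\sigma_a^++\omega\gtrsim\min(d,1)+\omega$. In $\cC$ we have $\partial_t\Phi_a=O(t)$. So at each point of $\cC$ either $\sigma_a\ge1/2$, or $|\partial_s\Phi_a|\ge c$ and $|\phi_t|\lesssim|\nabla^\perp\Phi_a\cdot\nabla\phi|+t|\phi_s|$. Together with $|m|\lesssim|r|+|\nabla\phi|$, this proves \eqref{n1} and \eqref{n2}.

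Let $J_0$ be a smooth divergence free field which vanishes near $\overline\Omega$ and equals $\vec e_2$ near infinity. The field
\begin{equation}\label{J0}
A(\nabla\Phi^\delta)-\delta(1-\delta^2)J_0\in H^k(D)
\end{equation}
is orthogonal to all gradients when $\delta\le\delta_*$. For $\delta>\delta_*$ it is a polynomial in $\delta-\delta_*$ whose coefficients of order at most three are orthogonal to all gradients. Integrating the quantum pressure term by parts, we find
\[
\cR[v]=\int_DG\cdot\nabla\phi+\ep^2\int_Dhm+\ep^2\int_{\partial\Omega}h_0m ,
\]
where $\omega^{-4}G$, $h$ and $h_0$ are bounded in every $H^k$. One more integration by parts shows that $\cR[Tv]$ has the same form. Finally $\|m\|_{L^2(\partial\Omega)}^2\lesssim\|m\|_2\|m\|_{H^1}\lesssim\omega^{-1/2}\ep^{-1}\|v\|_*^2$. As $\ep\le\omega^2$, this gives \eqref{n3}.
\end{proof}

\subsection{A priori estimates for the second variation}
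For $k,\kappa>0$, the lowest Neumann eigenvalue of $-\frac2{3k^2}\partial_\tau^2+2\kappa\tau$ on $(0,\infty)$ is $\Lambda(k)=\alpha(8/3)^{1/3}(\kappa/k)^{2/3}$. An elementary computation gives
\begin{equation}\label{airy}
\min_{k>0}\Big(\Lambda(k)+\frac{k^2}2\Big)=\Theta\sqrt\kappa .
\end{equation}

\begin{proposition}\label{coer}
Let $K<K_*$ and $\omega=\sqrt\ep$. If $\ep$ is small, then $Q_a[v]\ge c\|v\|_*^2$ for all $v\in\mathcal E$ and all $0\le\delta\le\delta_*+K\sqrt\ep$.
\end{proposition}

\begin{proof}
By \eqref{n2} it suffices to prove
\begin{equation}\label{goal}
Q_a[v]\ge c\sqrt\ep\,\|\nabla\phi\|_2^2-o(1)\|v\|_*^2
\end{equation}
along any sequence $\ep\to0$, $\delta\to\delta_0$. If $\delta_0<\delta_*$, then $\sigma_a\ge c$ and this is clear. So let $\delta_0=\delta_*$.

Fix a small $\theta>0$ and take a smooth partition $\sum_{j\ge0}\chi_j(s)^2=1$ as follows. The support of $\chi_0$ misses $\Sigma$. For $j\ge1$, $\chi_j$ is supported in a short arc $I_j$ around a point of $\Sigma$. Let $\kappa_j$, $\lambda_j$ and $q_j=\pm1/\sqrt3$ be the values of $\kappa$, $\lambda$ and $\partial_s\Phi^{\delta_*}$ at that point. Put $h=\ep^{1/4}$.

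On $\{d>h\}$ and on $\operatorname{supp}\chi_0\times(0,h)$ we have $\sigma_a\ge\sqrt\ep$ for small $\ep$. So there the integrand of \eqref{Qa} is at least $\sqrt\ep|\nabla\phi|^2$.

If the arcs are short enough, Theorem \ref{t0} shows that on $I_j\times(0,h)$
\[
|\partial_s\Phi_a-q_j|+|n_a-\tfrac23|\le\theta,\qquad \sigma_a\ge(1-\theta)2\kappa_jt-(K\lambda_j+\theta)\sqrt\ep .
\]
Also $\frac12r^2\ge2\theta^{-1}\sqrt\ep\,r^2$. Hence on this set the integrand of \eqref{Qa} is at least
\begin{equation}\label{frozen}
(1-C\theta)\Big[\frac38\ep^2m_s^2+\frac{\sqrt\ep}\theta(m+2q_j\phi_s)^2+\frac23\phi_t^2+2\kappa_jt\phi_s^2\Big]-(K\lambda_j+C\theta)\sqrt\ep\,\phi_s^2,
\end{equation}
up to terms whose integral is $o(1)\|v\|_*^2$. For the cross term we used $t|\phi_s\phi_t|\le\sqrt h\,(t\phi_s^2+\phi_t^2)$.

By Lemma \ref{sub} we may normalize $\phi$ so that $\|\phi\|_{L^2(\cC)}\lesssim\|v\|_*$. Multiply \eqref{frozen} by $\chi_j^2$ and move $\chi_j$ under the derivatives. Each term containing an $s$-derivative has a small coefficient, so the commutators contribute $o(1)\|v\|_*^2$.

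We may therefore assume that $m$ and $\phi$ have compact support in $s\in\R$, and take the Fourier transform in $s$. Write the frequency as $\xi=\ep^{-3/4}k$ and put $t=\sqrt\ep\,\tau$. After minimizing over $\hat m$, the integral of the bracket in \eqref{frozen} is at least
\[
\sqrt\ep\,\inf_{k>0}\Big(\Lambda_\ep(k)+\frac{k^2/2}{1+3\theta k^2/8}\Big)\int\phi_s^2 .
\]
Here $\Lambda_\ep(k)$ is the lowest Neumann eigenvalue of $-\frac2{3k^2}\partial_\tau^2+2\kappa_j\tau$ on $(0,\ep^{-1/4})$. The function $\Lambda_\ep$ decreases in $k$ and converges pointwise to $\Lambda$, while the second term increases in $k$. By \eqref{airy}, the infimum tends to $\Theta\sqrt{\kappa_j}$ as $\ep\to0$ and then $\theta\to0$.

Since $K<K_*$, we have $\Theta\sqrt\kappa-K\lambda\ge c$ on $\Sigma$. So for small $\theta$ each arc contributes at least $c\sqrt\ep\int\chi_j^2\phi_s^2-o(1)\|v\|_*^2$. Since $\sqrt\ep\int_\cC\phi_t^2=o(1)\|v\|_*^2$, summing over $j$ gives \eqref{goal}.
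\end{proof}

\subsection{Proof of Theorem \ref{t1}}
Let $\omega=\sqrt\ep$. Write $w=U-U_a=(m,\phi)$ and $W=V(w)$. Call $U$ \emph{admissible} if $w\in\mathcal E$ and $\|W\|_\infty\le\theta\sqrt\ep$. For such $U$, \eqref{n1} gives $|Q_U[v]-Q_a[v]|\lesssim\theta\|v\|_*^2$. We fix $\theta$ so small that
\begin{equation}\label{coerU}
Q_U[v]\ge c\|v\|_*^2\qquad\text{for all admissible }U .
\end{equation}
Thus admissible flows are stable. The admissible set is convex, so it contains at most one flow for each $\delta$.

We claim that every admissible flow satisfies
\begin{equation}\label{improve}
\|W\|_\infty\lesssim\ep^{13/24}.
\end{equation}
The equation gives $\int_0^1Q_{U_a+\tau w}[w]\,d\tau=-\cR[w]$. Hence $\|w\|_*\lesssim\ep^{11/8}$ and $\|W\|_2\lesssim\ep^{9/8}$.

Next let $F(x,W)=L(V_a+W)-L(V_a)-L'(V_a)[W]$. The equation reads $\int F'[V(v)]=-\cR[v]$, and $|\dot F'|\lesssim|W|$. By \eqref{ibp},
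\[
Q_U[Tw,v]=\cR[Tv]-\int_D\dot F'[V(v)] .
\]
Take $v=Tw$. Then \eqref{coerU}, \eqref{n1} and \eqref{n3} give $\|Tw\|_*\lesssim\ep^{7/8}$ for $T=T_0,T_1$.

Let $B=B_\ep(x_0)\cap D$. In the variable $y=(x-x_0)/\ep$, the system \eqref{mad} expresses $\Delta_yn$ and $\Delta_y(\Phi/\ep)$ as smooth functions of $V(U)$. The pair $U_a$ solves it up to $O(\ep^2)$, with Neumann data of size $O(\ep)$. Hence $|\Delta_ym|+|\Delta_y(\phi/\ep)|\lesssim|W|+\ep^2$. Two applications of the local $W^{2,p}$ estimates give
\begin{equation}\label{loc}
|W(x_0)|\lesssim\ep^{-1}\|W\|_{L^2(B)}+\ep .
\end{equation}

Suppose $d(x_0)\le3t_0/4$. In $\cC$ we have $|W|\lesssim|\phi_s|+|g|$, where $g=(r,\phi_t,\ep\nabla m)$. Lemma \ref{sub} gives $\|\phi_s\|_6\lesssim\|T_0w\|_*$. So
\[
\ep^{-1}\|\phi_s\|_{L^2(B)}\lesssim\ep^{-1/3}\ep^{7/8}=\ep^{13/24}.
\]
Moreover $\|g\|_2\lesssim\ep^{11/8}$ and $\|g_s\|_2\lesssim\|T_0w\|_*+\|W\|_2\lesssim\ep^{7/8}$. Therefore
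\[
\|g\|_{L^2(B)}^2\lesssim\ep\sup_s\int|g|^2dt\lesssim\ep\|g\|_2(\|g\|_2+\|g_s\|_2)\lesssim\ep^{13/4},
\]
that is, $\ep^{-1}\|g\|_{L^2(B)}\lesssim\ep^{5/8}$. If $d(x_0)>3t_0/4$, the last argument applies to a cutoff of $W$ itself, with $x_1$ and $T_1$ in place of $s$ and $T_0$. Now \eqref{loc} gives \eqref{improve}.

Fix a small $\ep$. Let $I$ be the set of $\delta\in[0,\delta_*+K\sqrt\ep]$ for which an admissible flow exists. It contains $0$, with $u\equiv1$. It is closed, because elliptic estimates bound $W$ in every $H^k$, so that we can pass to weak limits.

The set $I$ is also open. The linearized operator is coercive on $\mathcal E$ by \eqref{coerU}, and its principal part is diagonal. By the Lax--Milgram theorem and elliptic regularity, the implicit function theorem applies in the space $\{w\in\mathcal E:V(w)\in H^2\}$. The nearby solutions are admissible because \eqref{improve} is strictly better than the definition requires. Hence $I$ is the whole interval. Continuity in $\delta$ follows from uniqueness, and the estimate in the theorem follows from \eqref{improve}. \qed

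\section{Properties of Stable Flows}\label{s3}

In this section we prove the uniform derivative bound for stable flows. Nothing here depends on Theorem \ref{t0}. By the maximum principle every flow satisfies $|u|\le1$. Elliptic estimates then give $\ep^k|\nabla^ku|\le C_k$.

For a vector field $T$ we write $V=V(U)=(n,P,Z)$ and $V_j=V(T^jU)=(n_j,P_j,Z_j)$. We also set
\[
Y=|\ep\nabla V_1|+|n_1+2P\cdot P_1| .
\]

\subsection{Behavior at the scale of the healing length}

\begin{lemma}\label{slow}
Let $T=T_0$. For every $\theta>0$ there are $\eta\in(0,\theta)$ and $C$ such that, for small $\ep$, every stable $\eta$-regular flow satisfies
\[
n\ge\tfrac58,\qquad |\nabla\Phi|\le1,\qquad \|Y\|_4\le\theta\|V_1\|_4+C .
\]
\end{lemma}

\begin{proof}
Take a sequence of stable flows with $\eta\to0$ and $\ep\to0$, and blow up at arbitrary points $x_0$ by $x=x_0+\ep y$. A subsequence converges locally smoothly to a stable solution of constant modulus. The limit is defined in the plane, or in a half plane with the Neumann condition. It is not zero, since zero is unstable.

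By \eqref{mad}, the phase of the limit is harmonic and has a gradient of constant length. So the limit is a plane wave with constant velocity $P_0$ and density $n_0=1-|P_0|^2$. In the half plane, $P_0$ is tangent to the boundary. Test stability with $m=-2P_0\cdot\nabla\phi$, where $\phi$ is a long wave packet with wave vector parallel to $P_0$. By \eqref{Qa} this gives $|P_0|^2\le1/3$. The first two assertions follow.

For the third it suffices to show that for any $\theta>0$ there are $\eta$ and $C$ such that, for small $\ep$,
\begin{equation}\label{point}
Y(x_0)^4\le\theta\int_D\frac{|V_1(x)|^4}{(1+|x-x_0|/\ep)^3}\,\frac{dx}{\ep^2}+C .
\end{equation}
Indeed, we can then integrate over $x_0\in\operatorname{supp}T$.

If \eqref{point} fails, it fails along a sequence as above with $C\to\infty$. In particular $Y(x_0)\to\infty$. In the variable $y$, the pair $(Tn,T\Phi/\ep)$ solves the linearization of \eqref{mad} with Neumann conditions. The right side consists of commutators and is bounded in every $C^k$.

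Divide this pair by $Y(x_0)$ and subtract a constant from its second component. The weighted integral in \eqref{point} is then at most $1/\theta$. By elliptic estimates a subsequence converges locally smoothly to a solution of
\[
\frac{\Delta m}{2n_0}=m+2P_0\cdot\nabla\phi,\qquad n_0\Delta\phi+P_0\cdot\nabla m=0 .
\]
In the half plane we extend it by even reflection. Up to sign, the determinant of the symbol is
\[
\tfrac12|\xi|^4+n_0|\xi|^2-2(P_0\cdot\xi)^2\ge\tfrac12|\xi|^4 .
\]
So the tempered distributions $m$ and $\nabla\phi$ have Fourier transforms supported at the origin, and they are polynomials. The weighted $L^4$ bound forces them to be constant. Then $m+2P_0\cdot\nabla\phi=0$ as well. This contradicts the normalization at $x_0$.
\end{proof}

\subsection{The derivative estimate}

\begin{proposition}\label{key}
(i) There is $\eta_0>0$ such that, for small $\ep$, every stable $\eta_0$-regular flow satisfies $n\ge5/8$ and $\|\nabla T_0\Phi\|_4\le C$.

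\noindent (ii) Let $\Phi$ be a smooth solution of \eqref{cl} with $\sigma\ge0$. Let $T$ be a compactly supported smooth vector field tangent to $\partial\Omega$. Then
\[
\|\nabla T\Phi\|_4+\int_DA'(\nabla\Phi)[\nabla T^2\Phi,\nabla T^2\Phi]\le C,
\]
where $C$ depends only on $\|T\|_{C^3}$ and on the area of the support of $T$.
\end{proposition}

\begin{proof}
(i) Let $T=T_0$ and $N=\|V_1\|_4$. Apply Lemma \ref{slow} with a small $\theta$, so that also $|Z|\le\theta$. In this proof $C_0$ denotes absolute constants, while $C$ may depend on $\theta$ and $T$.

Applying \eqref{ibp} twice to \eqref{weak}, we get, for every $v\in C_c^\infty(\overline D)^2$,
\begin{equation}\label{twice}
Q_U[T^2U,v]=-\int_DL'''[V_1,V_1,V(v)]+2\dot L''[V_1,V(v)]+\ddot L'[V(v)] .
\end{equation}
We use this identity with two test functions.

First take $v=T^2U$. By \eqref{ibp} again,
\begin{align*}
3\int L'''[V_1,V_1,V_2]&=-\int L''''[V_1,V_1,V_1,V_1]+\dot L'''[V_1,V_1,V_1],\\
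2\int\dot L''[V_1,V_2]&=-\int\dot L'''[V_1,V_1,V_1]+\ddot L''[V_1,V_1],\\
\int\ddot L'[V_2]&=-\int\ddot L''[V_1,V_1]+\dddot L'[V_1].
\end{align*}
So $V_2$ disappears from the right side of \eqref{twice}. Only the quantum pressure contributes to the quartic term:
\[
L''''[V_1,V_1,V_1,V_1]=3n^{-5}n_1^2\,|nZ_1-n_1Z|^2\le C_0|V_1|^2(Y+\theta|V_1|)^2 .
\]
Here we used $|Z_1|=|\ep\nabla n_1|\le Y$. Lemma \ref{slow} now gives
\begin{equation}\label{null}
Q_U[T^2U]\le C_0\theta^2N^4+C(N^3+1).
\end{equation}

Next take $v=(|P_1|^2,0)$. Since $|\ep\nabla|P_1|^2|\le2|V_1|Y$, we have $Q_U[v]\le C_0N^4+C(N^3+1)$ and
\[
L'''[V_1,V_1,V(v)]\ge|P_1|^4-C_0|V_1|^3(Y+\theta|V_1|).
\]
Because $Q_U$ is nonnegative, $|Q_U[T^2U,v]|^2\le Q_U[T^2U]\,Q_U[v]$. Thus \eqref{twice} and \eqref{null} give
\[
\|P_1\|_4^4\le C_0\theta N^4+C(N^{7/2}+1).
\]
On the other hand $|V_1|\le C_0(|P_1|+Y)$. So $N\le C_0\|P_1\|_4+C$ when $\theta$ is small. We fix $\theta$ small enough, let $\eta_0$ be the corresponding $\eta$, and conclude that $N\le C$.

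(ii) The pair $U=(1-|\nabla\Phi|^2,\Phi)$ solves \eqref{weak} with $\ep=0$, and
\[
Q_U[v]=\int_D\tfrac12(m+2\nabla\Phi\cdot\nabla\phi)^2+A'(\nabla\Phi)[\nabla\phi,\nabla\phi]\ge0 .
\]
Now $Z=0$ and $Y\le C$. So the argument above applies with $\theta=0$. It bounds $N$, and then \eqref{null} bounds the integral.
\end{proof}

\section{Proof of Theorem \ref{t2}}\label{s4}

Throughout this section $U=(n,\Phi)$ is a stable $\eta_0$-regular flow with speed $\delta$, and \eqref{range} holds. By Proposition \ref{key}, $5/8\le n\le1$ and $\|\Phi_{ss}\|_{L^4(\cC)}\le C$.

\subsection{Step 1: distance to the approximate solution}
Let $U_0=(n_0,\Phi_0)$ be a smooth pair with $1/2\le n_0\le1$ and $w=U-U_0=(m,\phi)\in\mathcal E$. Consider the form \eqref{Q} along the segment $U_0+\tau w$, $0\le\tau\le1$, evaluated at $w$. Its last three terms are affine in $\tau$. In its first term the vector $n\nabla m-m\nabla n$ does not depend on $\tau$, and
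\[
\int_0^1\frac{d\tau}{(n_0+\tau m)^3}=\frac{n_0+n}{2n_0^2n^2}.
\]
Subtracting $\frac12Q_U[w]\ge0$, we obtain
\begin{multline}\label{trap}
2\int_0^1Q_{U_0+\tau w}[w]\,d\tau\\ \ge\int_D\varrho\,\frac{\ep^2}{4n_0^3}|n_0\nabla m-m\nabla n_0|^2+n_0|\nabla\phi|^2+2m\nabla\Phi_0\cdot\nabla\phi+\frac12m^2,
\end{multline}
where $\varrho=(z^2+z-1)/z^3$ and $z=n/n_0$. Since $5/8\le z\le2$, we have $\varrho\ge c>0$. If $\varrho\equiv1$, the right side is $Q_{U_0}[w]$.

\begin{lemma}\label{close}
The difference $w=U-U_a$ satisfies $\|w\|_*\lesssim\omega^{9/4}$. If $\omega=\sqrt\ep$, then also $\|n-n_a\|_\infty+\ep\|\nabla n\|_\infty\to0$ as $\ep\to0$, uniformly in $U$ and $\delta$.
\end{lemma}

\begin{proof}
Take $U_0=U_a$ in \eqref{trap}. The left side equals $-2\cR[w]$. So Lemma \ref{norms} gives
\[
\|w\|_*^2\lesssim\omega\|\nabla\phi\|_2^2+\omega^{11/2}.
\]
Let $S=\{d<B\omega\}$, with $B$ a large constant. Outside $S$ we have $\sigma_a\ge cB\omega$, so that part of $\omega\|\nabla\phi\|_2^2$ can be absorbed on the left. The term $\omega\int_S\phi_t^2$ can be absorbed too, by \eqref{n1}. Interpolation in $s$ and Lemma \ref{sub} give
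\[
\int_S\phi_s^2\lesssim\||D_s|^{2/3}\phi\|_{L^2(\cC)}^{3/2}\|\phi_{ss}\|_{L^2(S)}^{1/2}\lesssim\|w\|_*^{3/2}\omega^{1/8}.
\]
In the last step we used the $L^4$ bound on $\phi_{ss}$ and $|S|\lesssim\omega$. Hence $\|w\|_*^2\lesssim\omega^{9/8}\|w\|_*^{3/2}+\omega^{11/2}$, which is the first assertion.

If $\omega=\sqrt\ep$, it follows that $\|m\|_{32}\lesssim\|m\|_{H^1}\lesssim\ep^{1/8}$. Since $|\nabla m|\lesssim1/\ep$, we get $\ep^2\|m\|_\infty^{34}\lesssim\|m\|_{32}^{32}\lesssim\ep^4$. So $m\to0$ uniformly. Interpolation with $|\nabla^2m|\lesssim\ep^{-2}$ gives $\ep\nabla m\to0$ uniformly.
\end{proof}

\subsection{Step 2: uniqueness}
Let $K<K_*$ and $\omega=\sqrt\ep$. In \eqref{trap} take for $U_0$ the flow of Theorem \ref{t1}. The left side is zero, since $U$ and $U_0$ both solve \eqref{weak}. By Lemma \ref{close}, $\varrho\to1$ uniformly. So \eqref{coerU} gives $0\ge(c-o(1))\|w\|_*^2$, and $U=U_0$. This proves (i).

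\subsection{Step 3: nonexistence}
Let $K>K_*$ and $\delta\ge\delta_*+K\sqrt\ep$. Put $\omega=(\delta-\delta_*)/K$, so that \eqref{range} holds. We show that $U$ is unstable if $\omega$ is small.

Choose a point $(s_0,0)\in\Sigma$ at which $K\lambda>\Theta\sqrt\kappa$. By \eqref{airy} there are $k>0$ and a real $f\in C_c^\infty([0,\infty))$ with
\begin{equation}\label{neg}
\int_0^\infty\frac23f'^2+k^2\Big(2\kappa\tau+\frac{k^2}2-K\lambda\Big)f^2\,d\tau<0 .
\end{equation}
Take a real, nonzero $\chi\in C_c^\infty(\R)$ and define the complex pair $\tilde v=(\tilde m,\tilde\phi)$ by
\[
\tilde\phi=\omega^{3/2}e^{ik(s-s_0)/\omega^{3/2}}f\Big(\frac t\omega\Big)\chi\Big(\frac{s-s_0}{\omega^{2/3}}\Big),\qquad\tilde m=-2\nabla\Phi_a\cdot\nabla\tilde\phi .
\]
We write $Q[\tilde v]$ for $Q[\operatorname{Re}\tilde v]+Q[\operatorname{Im}\tilde v]$. The support $\Pi$ of $\tilde v$ has area of order $\omega^{5/3}$, and
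\[
|\tilde\phi_s|+|\tilde m|\lesssim1,\qquad|\tilde\phi_t|+\ep|\nabla\tilde m|\lesssim\omega^{1/2}.
\]

The function $\sigma^{\delta_*}(s,0)$ has a minimum at $s_0$, so it is $O(\omega^{4/3})$ on $\Pi$. Hence $\sigma_a=2\kappa t-K\lambda\omega+o(\omega)$ on $\Pi$. The integrand of \eqref{Qa} for $\tilde v$ is therefore
\[
\omega\chi^2\Big(\frac{\ep^2}{2\omega^4}k^4f^2+\frac23f'^2+k^2(2\kappa\tau-K\lambda)f^2\Big)+o(\omega),\qquad\tau=\frac t\omega .
\]
Since $\ep\le\omega^2$, \eqref{neg} gives
\begin{equation}\label{negQ}
Q_a[\tilde v]\le-c\,\omega^{8/3}.
\end{equation}

We now compare $Q_U$ with $Q_a$. Let $w=U-U_a=(m,\phi)$, $W=V(w)$ and $r=m+2\nabla\Phi_a\cdot\nabla\phi$. By \eqref{Q}, the integrand of $Q_U[\tilde v]-Q_a[\tilde v]$ is
\[
(r-6\,\partial_s\Phi_a\,\phi_s)|\tilde\phi_s|^2+O\big(\omega^{1/2}|W|+\ep^2|\nabla m|^2\big).
\]
Lemma \ref{close} and \eqref{n1} give
\[
\int_\Pi|r|+\omega^{1/2}|W|+\ep^2|\nabla m|^2\lesssim\omega^{5/6}\omega^{9/4}=o(\omega^{8/3}).
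\]

The remaining term is small because $|\tilde\phi_s|^2$ does not oscillate. The function $G=(1+\kappa t)\,\partial_s\Phi_a|\tilde\phi_s|^2$ satisfies $|G|\lesssim1$ and $|G_s|\lesssim\omega^{-2/3}$. So by Lemma \ref{sub},
\[
\Big|\int G\phi_s\,ds\,dt\Big|\le\||D_s|^{2/3}\phi\|_2\,\|G\|_2^{2/3}\|G_s\|_2^{1/3}\lesssim\omega^{\frac94+\frac56-\frac29}=\omega^{103/36}=o(\omega^{8/3}).
\]
With \eqref{negQ} we get $Q_U[\tilde v]<0$ for small $\omega$. This contradicts stability and proves (ii). \qed

\subsection{Proof of Corollary \ref{c1}}
Theorem \ref{t1} gives $\liminf(\delta_\ep-\delta_*)/\sqrt\ep\ge K_*$. Let $K>K_*$, and suppose that a family as in the definition of $\delta_\ep$ reaches the speed $\delta_*+K\sqrt\ep$. Its first member is $\eta_0$-regular. For small $\ep$, Lemma \ref{close} shows that every $\eta_0$-regular member with speed at most $\delta_*+K\sqrt\ep$ is in fact $\eta_0/2$-regular. By continuity all these members are $\eta_0$-regular. This contradicts Theorem \ref{t2}(ii). \qed

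\section{Proof of Theorem \ref{t0}}\label{s5}

From the preceding sections we use only Lemma \ref{sub} and Proposition \ref{key}(ii). The eigenvalues of $A'(P)$ are $1-3|P|^2$ and $1-|P|^2$. So solutions with $\inf\sigma>0$ and $\nabla\Phi-\delta\vec e_2\in\bigcap_kH^k$ are unique. By the implicit function theorem they persist under small changes of $\delta$ and depend smoothly on it. Let $[0,\delta_*)$ be the maximal interval starting at $0$ on which they exist. In Steps 1--5 we take $0<\delta<\delta_*$, and all bounds are independent of $\delta$.

\medskip\noindent
\textbf{Step 1: H\"older continuity of the velocity.}
In $\cC$ put $p=(\Phi_s,\Phi_t)$, $\Phi_j=\partial_s^j\Phi$ and $p_j=\partial_s^jp$. The equation takes the form
\[
\partial_s\cA_1+\partial_t\cA_2=0,\qquad\cA_2=0\ \text{ at }t=0 .
\]
Here $\cA(s,t,p)$ is a cubic polynomial in $p$ with smooth coefficients, and $\cA_2=(1+\kappa t)n\Phi_t$. The matrix $a=\partial_p\cA$ is $(1+\kappa t)A'(\nabla\Phi)$ written in these coordinates. The equation gives
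\begin{equation}\label{flux}
|\nabla_{s,t}\,\partial_s^j\cA_2|=|\partial_s^{j+1}\cA| .
\end{equation}

Put $e_j=\int_\cC a[p_j,p_j]\,ds\,dt$. Proposition \ref{key}(ii) with $T=T_0$ bounds $\|p_1\|_4$ and $e_2$. By \eqref{flux}, $\cA_2$ is bounded in $W^{1,4}\subset C^{1/2}$. So $|\Phi_t|\lesssim t^{1/2}$. After decreasing $t_0$ we have $a_{22}\ge1/2$, and the equation then bounds $\Phi_{tt}$ in $L^4$. Away from the boundary we apply the proposition to cutoffs of $\partial_{x_1}$ and $\partial_{x_2}$. Thus $\nabla\Phi$ is bounded in $C^{1/2}(\overline D)$.

\medskip\noindent
\textbf{Step 2: the far field.}
Let $\phi=\Phi-\delta x_2$ and $\tilde J=A(\nabla\Phi)-A(\delta\vec e_2)$. Testing the equation with $\phi$ gives
\[
\int_D\tilde J\cdot\nabla\phi=\int_{\partial\Omega}\phi\,A(\delta\vec e_2)\cdot\nu\le C .
\]
Now $\tilde J=\bar a\nabla\phi$, where $\bar a$ is the mean of $A'$ on the segment from $\delta\vec e_2$ to $\nabla\Phi$. By concavity of $1-3|P|^2$, the symmetric matrix $\bar a$ satisfies $\frac12(1-3\delta^2)\le\bar a\le1$. Hence
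\begin{equation}\label{energy}
\|\tilde J\|_2^2+(1-3\delta^2)\|\nabla\phi\|_2^2\le C .
\end{equation}

Suppose $\delta_*=1/\sqrt3$. Extend $\tilde J$ by $-A(\delta\vec e_2)$ in $\Omega$, and let $\delta\to\delta_*$. The flux $|A(P)|$ is maximal at the sonic speed. So a weak limit is a divergence free field in $L^2(\R^2)$ whose second component is nonpositive everywhere, and is a negative constant in $\Omega$. Its stream function is monotone in $x_1$ and changes by a definite amount across $\Omega$. It therefore oscillates by at least $c>0$ on almost every large circle. This contradicts the finiteness of its Dirichlet integral.

So $\delta_*<1/\sqrt3$, and $\|\nabla\phi\|_2\le C$. By Step 1 there is then a circle $|x|=R$ around $\Omega$, with $R\le C$, on which $\sigma\ge c$.

\medskip\noindent
\textbf{Step 3: the lower bound for $\sigma$.}
Let $\psi$ be the stream function, with $\nabla\psi=n(\partial_2\Phi,-\partial_1\Phi)$ and $\psi=0$ on $\partial\Omega$. Where $q=|\nabla\Phi|>0$, the pair $(\Phi,\psi)$ is a local coordinate system. Put
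\[
b=\int_q^{1/\sqrt3}\frac{1-\tau^2}\tau\,d\tau,\qquad g(b)=\frac\sigma{n^3}.
\]
Chaplygin's equations \cite{B2} for the flow angle $\vartheta$ read, up to orientation, $\vartheta_\Phi=-b_\psi$ and $\vartheta_\psi=g(b)b_\Phi$. Hence
\begin{equation}\label{chap}
b_{\psi\psi}+(g(b)b_\Phi)_\Phi=0 .
\end{equation}
The function $b$ is comparable to $\sigma$ near sonic speed, and it tends to $+\infty$ at stagnation points. Regarded as a linear equation, \eqref{chap} is also solved by $\psi$. By the minimum principle, $b\ge c$ for $|x|\ge R$, and $b\ge c|\psi|$ for $|x|\le R$.

If $\sigma\le1/2$ at a point of $\cC$, Step 1 shows that $|\psi|\ge ct$ there, provided $t_0$ is small. Thus $\sigma\ge ct$ in $\cC$.

Suppose next that $b(x_0)=\beta$ is small at a point with $d(x_0)\ge t_0/4$. By Step 1, $X=\Phi-\Phi(x_0)$ and $X'=\psi-\psi(x_0)$ are coordinates on a square $|X|,|X'|\le l$ of fixed size. On this square $g$ and $g'$ are bounded, and $b\ge c|X'|-\beta$. For large $N$ consider $b+X^2-NX'^2$ on the rectangle
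\[
|X|\le l,\qquad|X'|\le\min\big(l/\sqrt{2N},\,c/(2N)\big).
\]
If $\beta$ is small enough, depending on $N$, this function exceeds $\beta$ on the boundary. So it has an interior minimum. There $b_{\psi\psi}\ge2N$, $b_{\Phi\Phi}\ge-2$ and $|b_\Phi|\le2l$. For large $N$ this contradicts \eqref{chap}.

We have proved that $\sigma\ge c\min(d,1)$. Together with $|\Phi_t|\lesssim t^{1/2}$, this gives
\begin{equation}\label{ell}
a[\xi,\xi]\ge c(t\xi_1^2+\xi_2^2)\ \text{ in }\cC,\qquad\text{and so}\qquad\|\Phi_j\|_\cH^2\lesssim e_j .
\end{equation}

\medskip\noindent
\textbf{Step 4: higher derivatives.}
Away from $\partial\Omega$ the equation is now uniformly elliptic. Interior estimates and \eqref{energy} bound $\nabla\phi$ in $H^k(\{d>t_0/2\})$ for every $k$. In $\cC$ we prove by induction on $k\ge2$ that
\begin{equation}\label{Hk}
e_k+\|p_{k-1}\|_6+\sum_{j\le k-2}\|p_j\|_\infty\le C_k .
\end{equation}

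Write $\partial_s^j\cA=ap_j+G_j$. Then $G_j$ is a polynomial in $p_1,\dots,p_{j-1}$ with bounded coefficients. Each of its monomials has at most three such factors, and their indices add up to at most $j$. Since $p_j=(\Phi_{j+1},\partial_t\Phi_j)$ and $a_{22}\ge1/2$,
\begin{equation}\label{pj}
|p_j|\lesssim|\Phi_{j+1}|+|\partial_s^j\cA_2|+|G_j| .
\end{equation}

For $k=2$ we have $\|\partial_s^2\cA\|_2\lesssim e_2^{1/2}+\|p_1\|_4^2+1\le C$. By \eqref{flux}, $\partial_s\cA_2$ is bounded in $H^1\subset L^6$. By Lemma \ref{sub}, $\Phi_2$ is bounded in $L^6$. So \eqref{pj} gives \eqref{Hk}.

Let $k\ge3$, assume \eqref{Hk} for $k-1$, and put $N=\|p_{k-1}\|_3$. Write $G_k=k(\partial_sa)p_{k-1}+G$, where $G$ involves only $p_j$ with $j\le k-2$. Apply $\partial_s^k$ to the equation and test with $\Phi_k$. The boundary term at $t=t_0$ is bounded. Integrating by parts in $s$, we get
\[
e_k=\frac k2\int(\partial_s^2a)[p_{k-1},p_{k-1}]+\int\partial_sG\cdot p_{k-1}+O(1)\lesssim1+N^3 .
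\]
Here we used that $p_1,\dots,p_{k-2}$ are bounded in $L^6$ and that $\|p_2\|_3\le N+C$. In the same way,
\[
\|\partial_s^k\cA\|_2\lesssim e_k^{1/2}+N+1,\qquad\|\partial_s^{k-1}\cA\|_2+\|G_{k-1}\|_3\lesssim1 .
\]
By \eqref{flux} and the Gagliardo--Nirenberg inequality, $\|\partial_s^{k-1}\cA_2\|_3\lesssim(e_k^{1/2}+N+1)^{1/3}$. Lemma \ref{sub} gives $\|\Phi_k\|_3\lesssim e_k^{11/36}$. So \eqref{pj} yields $N\lesssim1+e_k^{11/36}$, and therefore
\[
e_k\lesssim1+e_k^{11/12}.
\]
Hence $e_k$ and $N$ are bounded.

Now $\Phi_{k-1}$ and $\partial_s^{k-2}\cA_2$ are bounded in $W^{1,3}\subset L^\infty$. By \eqref{pj}, $p_{k-2}$ is bounded, and then so is $G_{k-1}$. Finally $\Phi_k$ and $\partial_s^{k-1}\cA_2$ are bounded in $L^6$, and so is $p_{k-1}$. This proves \eqref{Hk}.

As $a_{22}\ge1/2$, the normal derivatives are obtained from the equation. Thus $\nabla\phi$ is bounded in every $H^k(D)$.

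\medskip\noindent
\textbf{Step 5: derivatives in $\delta$.}
Suppose that $\nabla\partial_\delta^i\phi$ is bounded in every $H^k$ for $i<j$, and let $\varphi=\partial_\delta^j\phi$. Differentiating the orthogonality relation for \eqref{J0}, we get
\[
\int_D\big(A'(\nabla\Phi)\nabla\varphi+G\big)\cdot\nabla\zeta=0\qquad\text{for all }\zeta\in\dot H^1(D),
\]
where $G$ is bounded in every $H^k$. Take $\zeta=\varphi$. In $\cC$ we integrate the term of $G\cdot\nabla\varphi$ containing $\varphi_s$ by parts, and we use Lemma \ref{sub} and \eqref{ell}. This bounds $\int_DA'(\nabla\Phi)[\nabla\varphi,\nabla\varphi]$. Interior estimates then bound $\nabla\varphi$ in $H^k(\{d>t_0/2\})$.

In $\cC$ put $\varphi_k=\partial_s^k\varphi$ and $\tilde e_k=\int_\cC a[\nabla_{s,t}\varphi_k,\nabla_{s,t}\varphi_k]$. The integration by parts of Step 4 and Lemma \ref{sub} give
\[
\tilde e_k\lesssim1+\sum_{i<k}\|\nabla\varphi_i\|_2^2,\qquad\|\nabla\varphi_i\|_2^2\lesssim\tilde e_i+\tilde e_i^{2/3}\tilde e_{i+1}^{1/3}.
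\]
By induction every $\tilde e_k$ is bounded. The equation again gives the normal derivatives.

So all derivatives in $\delta$ are bounded in all $H^k$, and the family extends smoothly to $\delta_*$. If $\Sigma$ were empty, the implicit function theorem would continue it beyond $\delta_*$. On $\partial\Omega$ the boundary condition gives $\partial_t|\nabla\Phi|^2=-2\kappa|\nabla\Phi|^2$. Hence $\partial_t\sigma^{\delta_*}=2\kappa$ on $\Sigma$, and this is positive by Step 3. Since $\sigma^\delta>0$ for $\delta<\delta_*$, we have $\lambda\ge0$ on $\Sigma$. This proves (i) and (ii).

\medskip\noindent
\textbf{Step 6: symmetric obstacles.}
Now let $\delta=\delta_*$, and let a dot denote $\partial_\delta$. By uniqueness $\Phi^\delta$ is even in $x_1$. So $\psi$ and $\dot\psi$ vanish on the boundary of $D^+=D\cap\{x_1>0\}$. They solve the equations
\[
\dv\frac{\nabla\psi}n=0,\qquad\dv\frac{A'(\nabla\Phi)\nabla\dot\psi}{n\sigma}=0,
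\]
which are elliptic in $D$. At infinity their gradients tend to positive multiples of $\vec e_1$. So both functions are positive far out in $D^+$. By the maximum principle they are positive in all of $D^+$.

Let $x_0\in\Sigma$. The boundary points on the axis are stagnation points, so by symmetry we may assume that $x_0$ lies in $\{x_1>0\}$. Use the coordinates $X=\Phi-\Phi(x_0)$ and $\psi\ge0$ near $x_0$, and put $\gamma=\sigma/n$. The linearized equation reads
\[
\dot\psi_\psi=\gamma\dot\Phi_X,\qquad\dot\psi_X=-n^2\dot\Phi_\psi .
\]
Hence $\mathcal L\dot\psi=0$, where $\mathcal L=\partial_X(n^{-2}\partial_X)+\partial_\psi(\gamma^{-1}\partial_\psi)$.

On the rectangle $|X|<l$, $0<\psi<l'$, with $l$ small and $Nl'^2\le1$, let
\[
h=\int_0^\psi\gamma(X,\tau)\Big(1-\frac{2X^2}{l^2}+N\tau^2\Big)d\tau .
\]
Then $\mathcal Lh\ge2N\psi-C(l)\psi\ge0$ for large $N$. Also $h\le0$ on the bottom and on the sides. On the top, $\dot\psi\ge ch$ for some $c>0$. By the maximum principle, $\dot\psi\ge ch$ in the whole rectangle.

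On $X=0$ this gives $\int_0^\psi\gamma\dot\Phi_X\,d\tau\ge c\int_0^\psi\gamma\,d\tau$. Letting $\psi\to0$, we get $\dot\Phi_X(x_0)\ge c$. Therefore
\[
\lambda(x_0)=6\nabla\Phi\cdot\nabla\dot\Phi\,(x_0)=2\dot\Phi_X(x_0)>0 .
\]
This proves (iii). \qed

\begin{thebibliography}{99}

\bibitem{ABGS} Y. Almog, L. Berlyand, D. Golovaty and I. Shafrir, Existence of superconducting solutions for a reduced Ginzburg--Landau model in the presence of strong electric currents, arXiv:1611.02732.

\bibitem{B1} L. Bers, Existence and uniqueness of a subsonic flow past a given profile, \emph{Comm. Pure Appl. Math.} 7 (1954), 441--504.

\bibitem{B2} L. Bers, \emph{Mathematical Aspects of Subsonic and Transonic Gas Dynamics}, Wiley, New York, 1958.

\bibitem{C} S. J. Chapman, Superheating field of type II superconductors, \emph{SIAM J. Appl. Math.} 55 (1995), 1233--1258.

\bibitem{CDSW} G.-Q. Chen, C. M. Dafermos, M. Slemrod and D. Wang, On two-dimensional sonic-subsonic flow, \emph{Comm. Math. Phys.} 271 (2007), 635--647.

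\bibitem{FPR} T. Frisch, Y. Pomeau and S. Rica, Transition to dissipation in a model of superflow, \emph{Phys. Rev. Lett.} 69 (1992), 1644--1647.

\bibitem{GVC} N. Geracitano, F. Viola and V. Citro, Stationary superfluid wakes above the critical velocity, arXiv:2611.37747.

\bibitem{G} D. Gilbarg, Comparison methods in the theory of subsonic flows, \emph{J. Rational Mech. Anal.} 2 (1953), 233--251.

\bibitem{GS} D. Gilbarg and M. Shiffman, On bodies achieving extreme values of the critical Mach number, I, \emph{J. Rational Mech. Anal.} 3 (1954), 209--230.

\bibitem{GLQW} C. Gui, S. Lai, G. Qin and J. Wei, Planar Gross--Pitaevskii traveling waves at every subsonic speed, arXiv:2609.08906.

\bibitem{HB} C. Huepe and M.-E. Brachet, Scaling laws for vortical nucleation solutions in a model of superflow, \emph{Phys. D} 140 (2000), 126--140.

\bibitem{JPR} C. Josserand, Y. Pomeau and S. Rica, Vortex shedding in a model of superflow, \emph{Phys. D} 134 (1999), 111--125.

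\bibitem{LW} F.-H. Lin and J. Wei, Superfluids passing an obstacle and vortex nucleation, arXiv:1804.09750.

\bibitem{PNB} C.-T. Pham, C. Nore and M.-E. Brachet, Boundary layers and emitted excitations in nonlinear Schr\"odinger superflow past a disk, \emph{Phys. D} 210 (2005), 203--226.

\bibitem{R} S. Rica, A remark on the critical speed for vortex nucleation in the nonlinear Schr\"odinger equation, \emph{Phys. D} 148 (2001), 221--226.

\bibitem{TCS} M. K. Transtrum, G. Catelani and J. P. Sethna, Superheating field of superconductors within Ginzburg--Landau theory, \emph{Phys. Rev. B} 83 (2011), 094505.

\end{thebibliography}
\end{document}
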